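\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Solitary water waves without symmetry]{Fully localized solitary water waves without any symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study solitary waves of the three-dimensional irrotational water wave problem with gravity and surface tension, on water of infinite or large finite depth. We prove that at every speed slightly below $\sqrt2$, the least speed of linear deep-water waves, there is a fully localized solitary wave whose surface is invariant under no isometry of the plane except the identity. For each $N\geq4$ we also obtain waves with $N$ lumps and no fore-aft symmetry. The envelope of each lump is close to the ground state of $-\Delta U+U=U^3$ in $\R^2$. The lumps are held in place by a balance between the overlap of their tails and the mean flow which they induce.
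\end{abstract}
\maketitle

\section{Introduction}
This paper is concerned with the steady water wave problem
\begin{equation}\label{ww}
\left\{\begin{array}{ll}
\Delta\varphi=0&\text{in }-h<x_3<\eta(x),\\
\varphi_{x_3}-\nabla\eta\cdot\nabla_x\varphi+c\,\eta_{x_1}=0&\text{on }x_3=\eta(x),\\
-c\,\varphi_{x_1}+\frac12|\nabla\varphi|^2+\eta-\dv\dfrac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}=0&\text{on }x_3=\eta(x),\\
\varphi_{x_3}=0&\text{on }x_3=-h,\text{ if }h<\infty.
\end{array}\right.
\end{equation}
Here $x=(x_1,x_2)\in\R^2$, $\eta$ is the free surface, $\varphi$ is the velocity potential, $h$ is the depth and $c$ is the speed of propagation in the $x_1$-direction. Gravity and surface tension are normalized to one. A \emph{fully localized solitary wave} is a nontrivial solution with $\nabla\varphi\in L^2$ and $\eta(x)\to0$ as $|x|\to\infty$. The problem is invariant under reflection in $x_1$ and in $x_2$. We ask whether a solitary wave must inherit any of this symmetry.

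For two-dimensional supercritical gravity waves the answer is yes, by a theorem of Craig and Sternberg \cite{cs}. With surface tension the picture is richer. In two dimensions and finite depth, Buffoni, Groves and Toland \cite{bgt} found infinitely many multi-pulse waves by reduction to an ordinary differential equation, a method which is not available for waves localized in two directions. On deep water, asymmetric solitary waves were computed by Wang, Vanden-Broeck and Milewski \cite{wvm} in two dimensions, and by Wang and Vanden-Broeck \cite{wv} for a three-dimensional model equation. For constructions of asymmetric \emph{periodic} waves we refer to \cite{wyz} and, for a model equation, to \cite{ms}.

Fully localized solutions of \eqref{ww} in finite depth were obtained by Groves and Sun \cite{gs} and by Buffoni, Groves, Sun and Wahl\'en \cite{bgsw} for strong surface tension, and by Buffoni, Groves and Wahl\'en \cite{bgw1} for weak surface tension. These variational proofs leave the symmetry of the wave undecided. For nonexistence in the absence of surface tension, see \cite{ln}. The work closest to ours is \cite{bgw2}. For $h=\infty$ and $c$ slightly below $\sqrt2$ it gives two waves with a single lump, both even in $x_1$ and in $x_2$. To our knowledge, no fully localized solution of \eqref{ww} has been shown to be asymmetric, in any depth.

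\medskip
We need some notation. Throughout the paper $\ve>0$ is small and
\begin{equation}\label{par}
c^2=2(1-\ve^2),\qquad \ve^{-2}\leq h\leq\infty .
\end{equation}
All estimates are uniform in $h$. Let $U$ be the positive radial decaying solution of $-\Delta U+U=U^3$ in $\R^2$, and let $T=\mathrm{diag}(\sqrt2,1)$. The positions of the lumps will be governed by
\begin{equation}\label{E}
\E(z_1,\dots,z_N)=\sum_{i<j}K(z_i-z_j),\qquad K(y)=\frac{y_1^2-y_2^2}{(y_1^2+2y_2^2)^{5/2}}.
\end{equation}

\begin{definition}\label{def}
Let $z_1=0,z_2,\dots,z_N\in\R^2$ have mutual distances at least $1$, let $E$ be the set of pairs $ij$ with $|z_i-z_j|=1$, and let $\sigma_1,\dots,\sigma_N\in\{\pm1\}$. We call $(z,\sigma)$ a \emph{balanced cluster} if the following conditions hold.
\begin{itemize}
\item[(B1)] The constraints $|z_i-z_j|=1$, $ij\in E$, have independent differentials at $z$, and $z$ is a nondegenerate critical point of $\E$ on the manifold defined by these constraints and $z_1=0$.
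\item[(B2)] The Lagrange multipliers $\lambda_{ij}=\lambda_{ji}$, defined by
\begin{equation}\label{lag}
\sum_{j\neq i}\nabla K(z_i-z_j)+\sum_{j:\,ij\in E}\lambda_{ij}(z_i-z_j)=0,\qquad i=1,\dots,N,
\end{equation}
satisfy $\sigma_i\sigma_j\lambda_{ij}>0$.
\item[(B3)] The quadratic form $\sum_{ij\in E}\lambda_{ij}(\psi_i-\psi_j)^2$ is nondegenerate on the space $\{\psi\in\R^N:\psi_1=0\}$.
\end{itemize}
\end{definition}

We can now state our results. The first one answers the question above.

\begin{theorem}\label{th1}
Assume \eqref{par}.
\begin{itemize}
\item[(a)] For all sufficiently small $\ve$, problem \eqref{ww} has a fully localized solitary wave such that $\eta$ is invariant under no isometry of $\R^2$ other than the identity. It has the form \eqref{form} below with $N=4$.
\item[(b)] For every $N\geq4$ there is $\ve_N>0$ such that, for $\ve<\ve_N$, problem \eqref{ww} has a fully localized solitary wave of the form \eqref{form} with $N$ lumps, which is invariant under no reflection in a line $x_1=\mathrm{const}$ and under no nontrivial rotation.
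\end{itemize}
\end{theorem}

In particular, the number of geometrically distinct asymmetric waves of a given speed tends to infinity as $\ve\to0$. Theorem \ref{th1} follows from a general gluing result.

\begin{theorem}\label{th2}
Let $(z,\sigma)$ be a balanced cluster and assume \eqref{par}. For all sufficiently small $\ve$, problem \eqref{ww} has a fully localized solitary wave with $\eta\in H^3(\R^2)\cap C^3(\R^2)$ and
\begin{equation}\label{form}
\eta(x)=\frac{4\ve}{\sqrt{11}}\sum_{j=1}^N\sigma_jU(\ve Tx-q_j)\cos(x_1+\vartheta)+\mathcal R(x)
\end{equation}
for some $\vartheta\in\R$ and $q_j\in\R^2$. As $\ve\to0$,
\[
q_j/|\log\ve|\to z_j,\qquad \|\mathcal R\|_{L^2}+\ve^{-1}\|\mathcal R\|_{L^\infty}\to0 .
\]
\end{theorem}

We make no claim about stability, nor that our waves lie on the branches computed in \cite{wv}.

\medskip
The idea of the proof comes from the work of Wei and Yang \cite{wy} on the fractional Gierer--Meinhardt system; see also \cite{dkw} for the classical system in the plane. There a field driven by $u^2$ is eliminated. The nonsmooth part of its Green function produces a weak algebraic force between \emph{all} pairs of bumps, and this force is balanced against the overlap of the tails in a Lyapunov--Schmidt reduction. In \eqref{ww} the corresponding field is the mean flow driven by the squared envelope, which is known from the formal theories of Dysthe \cite{dy}, Hogan \cite{ho}, and Akylas, Dias and Grimshaw \cite{adg}. It appears one order beyond the Schr\"odinger approximation justified in \cite{bgw2}. We justify this next order, and find that lumps with positions $q_j$ and phases $\theta_j$ have the reduced energy
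\begin{equation}\label{Xi}
\Xi(q,\theta)=\sum_{i<j}\Big(-\cos(\theta_i-\theta_j)\Psi(|q_i-q_j|)+\ve\beta K(q_i-q_j)\Big),
\end{equation}
where $\Psi$ decays exponentially and $\beta>0$. At distances of order $|\log\ve|$ the first term acts as a rigid bar between neighbors. The bar carries tension if they are in phase and compression if they are out of phase. Signs are used in a similar way in \cite{ampw}. The anisotropy of $K$ then allows asymmetric equilibria. The common phase is not determined at this order, and without symmetry it cannot be prescribed. We find it by a topological argument.

\medskip
The paper is organized as follows. Section 2 contains the variational formulation, and Section 3 sets up the proof. We study the linear operator in Section 4, the mean flow in Section 5 and the interaction of the lumps in Section 6. The reduction is carried out in Section 7, and the theorems are proved in Section 8. The clusters needed for Theorem \ref{th1} are constructed in the appendix.

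\section{Preliminaries}
We write $\eta(x)=\int\hat\eta(k)e^{ik\cdot x}dk$, $D=-i\nabla$, $\langle k\rangle=1+|k|$, $\be=(1,0)$ and
\[
|\eta|_p=\|\langle k\rangle^3\hat\eta\|_{L^p},\qquad p=1,2 .
\]
We shall use the Fourier multipliers
\[
G_0=|k|\tanh(h|k|),\quad M_h=\frac{k\otimes k}{G_0},\quad V=M_h\be,\quad f_h=\be\cdot M_h\be,\quad f=f_\infty=\frac{k_1^2}{|k|}.
\]
Since $|M_h-M_\infty|=2|k|/(e^{2h|k|}-1)$, we have
\begin{equation}\label{depth}
|M_h-M_\infty|\leq 1/h\leq\ve^2\ \text{ for all }k,\qquad |M_h-M_\infty|\leq Ce^{-h}\ \text{ for }|k|\geq\tfrac12 .
\end{equation}

Let $J=\mathcal P-c^2\LL$, where
\begin{align*}
\mathcal P(\eta)&=\int\Big(\tfrac12\eta^2+\sqrt{1+|\nabla\eta|^2}-1\Big)dx,\\
\LL(\eta)&=\max_w\Big\{\int\eta_{x_1}w(x,\eta(x))\,dx-\frac12\int_{-h<x_3<\eta}|\nabla w|^2\Big\}.
\end{align*}
The maximizer $w$ is harmonic, and $\varphi=-cw$ satisfies all of \eqref{ww} except the third equation. The $L^2$-gradient of $\LL$ is the trace of $-w_{x_1}-\frac12|\nabla w|^2$ on the surface, so the third equation reads $J'(\eta)=0$. This is the variational principle of \cite{bgsw,bgw1,bgw2}. We look for critical points with $|\eta|_1$ small and $|\eta|_2$ finite. Such an $\eta$ belongs to $H^3\cap C^3$ and tends to zero at infinity, and $\varphi$ is a classical solution by Schauder theory.

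\begin{lemma}\label{le2.1}
If $|\eta|_1$ is small and $|\eta|_2<\infty$, then $J(\eta)=\sum_{n\geq2}J_n(\eta)$, where
\begin{equation}\label{symb}
J_n(\eta)=\int_{k^1+\dots+k^n=0}j_n(k^1,\dots,k^n)\prod_i\hat\eta(k^i),\qquad |j_n|\leq C^n\prod_i\langle k^i\rangle .
\end{equation}
For real or complex $\eta$ and $p=1,2$, the $J_n$ and their $L^2$-gradients satisfy
\begin{equation}\label{tame}
|J_n(\eta)|\leq C^n|\eta|_1^{n-2}|\eta|_2^2,\qquad |\langle D\rangle^{-2}J_n'(\eta)|_p\leq C^n|\eta|_1^{n-2}|\eta|_p .
\end{equation}
\end{lemma}

\begin{proof}
For $\mathcal P$, \eqref{symb} follows from the binomial series. For $\LL$, substitute $x_3=t+\varrho(t)\eta(x)$, where $-h<t<0$ and $\varrho=1+t/h$. The Dirichlet integral becomes
\[
\int\Big((1+\tfrac\eta h)|\nabla_xw|^2-2\varrho w_t\nabla\eta\cdot\nabla_xw+\frac{1+\varrho^2|\nabla\eta|^2}{1+\eta/h}w_t^2\Big)=\big((I-A)\nabla w,\nabla w\big)_{L^2}.
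\]
Here $A=\sum_{m\geq1}A_m$, and $A_m$ is a matrix of homogeneous polynomials of degree $m$ in $(\eta,\nabla\eta)$ whose coefficients are uniformly bounded functions of $t$. The linear term in $\LL$ equals $(\nabla w_0,\nabla w)_{L^2}$, where $w_0$ is the harmonic function in the flat layer with Neumann data $\eta_{x_1}$ on top and zero on the bottom. Let $\mathbb P$ be the orthogonal projection of $L^2$ onto gradients. The maximizer solves $\nabla w=\nabla w_0+\mathbb PA\nabla w$, and hence
\[
\LL(\eta)=\frac12\sum_{r\geq0}\big(\nabla w_0,(\mathbb PA)^r\nabla w_0\big)_{L^2}.
\]

Take the Fourier transform in $x$. Since $\mathbb P$ commutes with horizontal translations, it acts for each $k$ as an orthogonal projection of $\mathcal H=L^2((-h,0);\mathbb C^3)$. Moreover $\widehat{\nabla w_0}=\mathbf w(k)\hat\eta(k)$ with $\|\mathbf w(k)\|_{\mathcal H}^2=f_h(k)\leq\langle k\rangle$. The part of $\LL$ of degree $n$ is a sum over the at most $2^n$ products $\mathbb PA_{m_1}\cdots\mathbb PA_{m_r}$ with $\sum m_i=n-2$. Each of them has a symbol bounded by $C^n\prod\langle k^i\rangle$. This proves \eqref{symb}.

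Since $\langle k+k'\rangle\leq\langle k\rangle\langle k'\rangle$, it follows that $\langle k\rangle|\widehat{J_n'(\eta)}|$ is at most $C^n$ times the convolution of $n-1$ copies of $\langle k\rangle^3|\hat\eta|$. Young's inequality now gives \eqref{tame}.
\end{proof}

\begin{lemma}\label{le2.2}
If $\hat\eta$ has compact support, the first terms of $\LL$ are
\begin{gather*}
\LL_2=\frac12\int\eta f_h(D)\eta,\qquad \LL_3=\frac12\int\eta\big(\eta_{x_1}^2-|V\eta|^2\big),\\
\LL_4=\frac12\int(\eta V\eta)\cdot M_h(D)(\eta V\eta)+\frac12\int\eta^2\,V\eta\cdot\nabla\eta_{x_1}.
\end{gather*}
\end{lemma}

\begin{proof}
For $h=\infty$ this is contained in \cite[Section 2]{bgw2}. In general $\LL=\frac12\int\eta_{x_1}G(\eta)^{-1}\eta_{x_1}$, where the Dirichlet--Neumann operator has the expansion $G_0+G_1+G_2+\cdots$ of \cite{csu}, with
\[
G_1=-\dv\eta\nabla-G_0\eta G_0,\qquad G_2=G_0\eta G_0\eta G_0+\tfrac12\Delta\eta^2G_0+\tfrac12G_0\eta^2\Delta .
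\]
Put $\Phi=G_0^{-1}\eta_{x_1}$, so that $\nabla\Phi=-V\eta$ and $G_1\Phi=\dv(\eta V\eta)-G_0(\eta\eta_{x_1})$. Then $\LL_3=-\frac12\int\Phi G_1\Phi$ and $\LL_4=\frac12\int G_1\Phi\,G_0^{-1}G_1\Phi-\frac12\int\Phi G_2\Phi$. In $\LL_4$ the terms $\int\eta\eta_{x_1}G_0(\eta\eta_{x_1})$ cancel. What remains is the term with $M_h$ and $-\frac12\int\eta_{x_1}\dv(\eta^2V\eta)$.
\end{proof}

From now on $H^1=H^1(\R^2;\mathbb C)$ is regarded as a real Hilbert space, with product $(\cdot,\cdot)$ and norm $\|\cdot\|$. For a function $\gamma$ of $\xi=(\xi_1,\dots,\xi_4)\in(\R^2)^4$ we set
\[
\Gamma[\gamma](u_1,\dots,u_4)=4\pi^2\re\int_{\xi_1-\xi_2+\xi_3-\xi_4=0}\gamma(\xi)\,\hat u_1(\xi_1)\overline{\hat u_2(\xi_2)}\hat u_3(\xi_3)\overline{\hat u_4(\xi_4)}\,d\xi_1d\xi_2d\xi_3
\]
and $\Gamma[\gamma](u)=\Gamma[\gamma](u,u,u,u)$. Thus $\Gamma[1](u)=\int|u|^4$.

\begin{lemma}\label{le2.3}
If $|\gamma|\leq\langle\xi\rangle^{3/2}$, then $|\Gamma[\gamma](u_1,\dots,u_4)|\leq C\prod\|u_i\|$.
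\end{lemma}

\begin{proof}
We may assume $\hat u_i\geq0$. On the domain of integration the two largest frequencies are comparable, so $\langle\xi\rangle^{3/2}\leq C\sum_{i<j}\langle\xi_i\rangle^{3/4}\langle\xi_j\rangle^{3/4}$. Now use H\"older's inequality with $H^{1/4}\subset L^{8/3}$ and $H^1\subset L^8$.
\end{proof}

\section{The plan of the proof}
We first eliminate all frequencies away from those of the carrier wave. The quadratic part of $J$ is $J_2=\frac12\int\eta\,g(D)\eta$, where
\begin{equation}\label{g}
g(k)=1+|k|^2-c^2f_h=(|k|-1)^2+\frac{2k_2^2}{|k|}+2\ve^2f-c^2(f_h-f).
\end{equation}
As in \cite{bgw2}, let $\chi$ be the characteristic function of $\Omega=B_{1/10}(\be)\cup B_{1/10}(-\be)$. By \eqref{depth}, $g\geq C^{-1}\langle k\rangle^2$ outside $\Omega$. We use the norm
\[
\|\eta\|_*=|\eta|_1+\nu|\eta|_2,\qquad \nu=\ve|\log\ve|^{1/2}.
\]

\begin{lemma}\label{le3.1}
There is $\rho_0>0$, independent of $\ve$, with the following property. For $v=\chi(D)v$ with $\|v\|_*<\rho_0$, the equation $(1-\chi(D))J'(v+\Theta)=0$ has a solution $\Theta(v)$, analytic in $v$, with $\chi(D)\Theta=0$ and $\|\Theta(v)\|_*\leq C\|v\|_*^2$. If $v$ is a critical point of $\tilde J(v)=J(v+\Theta(v))$, then $v+\Theta(v)$ is a critical point of $J$. Moreover, for real or complex $v$,
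\begin{equation}\label{six}
|\tilde J(v)-J_2(v)-\tilde J_4(v)|\leq C\nu^{-2}\|v\|_*^6,\qquad \tilde J_4=J_4-\frac12\int J_3'\,g(D)^{-1}J_3' .
\end{equation}
\end{lemma}

\begin{proof}
The equation is
\[
\Theta=-g(D)^{-1}(1-\chi(D))\sum_{n\geq3}J_n'(v+\Theta).
\]
By \eqref{tame}, the right side is a holomorphic function of $v+\Theta$ on a complex ball of fixed radius, and it is bounded there by $C\|v+\Theta\|_*^2$. Cauchy's estimate and the contraction principle give $\Theta(v)$, which is real when $v$ is real. The statement on critical points follows from the chain rule.

By \eqref{tame} again, $\tilde J$ is holomorphic and bounded by $C\nu^{-2}$ on a ball of fixed radius. By induction, the Taylor term of $\Theta$ of degree $n$ has its spectrum in the $n$-fold sum $\overline\Omega+\dots+\overline\Omega$. For $n=3$ and $n=5$ this sum does not contain $0$, so by \eqref{symb} the terms of $\tilde J$ of degrees $3$ and $5$ vanish. The spectrum of $J_3'(v)$ does not meet $\Omega$, so the quadratic term of $\Theta$ is $-g(D)^{-1}J_3'(v)$. This gives the formula for $\tilde J_4$. Cauchy's estimate yields \eqref{six} after decreasing $\rho_0$.
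\end{proof}

Next we pass to the envelope. On $\Omega_\ve=\{\xi\in\R^2:|\ve T\xi|<1/10\}$ let $m_\ve(\xi)=g(\be+\ve T\xi)/(2\ve^2)$. By \eqref{g}, \eqref{depth} and Taylor's formula, $m_\ve$ is comparable to $1+|\xi|^2$, and
\[
m_\ve=1+|\xi|^2+\ve P(\xi)+O(\ve^2\langle\xi\rangle^4)
\]
with a fixed cubic polynomial $P$. Following \cite{bgw1}, we absorb the dispersion into a multiplier. Let $b_\ve=((1+|\xi|^2)/m_\ve)^{1/2}$ in $\Omega_\ve$, and $b_\ve=0$ elsewhere. Then $b_\ve$ is uniformly bounded and
\begin{equation}\label{b}
b_\ve(\xi)=1-\frac{\ve P(\xi)}{2(1+|\xi|^2)}+O(\ve^2\langle\xi\rangle^2)\quad\text{in }\Omega_\ve .
\end{equation}
With $a=4/\sqrt{11}$ we define, for $u\in H^1$,
\[
v[u](x)=a\ve\re\big((b_\ve(D)u)(\ve Tx)\,e^{ix_1}\big).
\]
Since $\int_{\Omega_\ve}\langle\xi\rangle^{-2}\leq C|\log\ve|$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{vu}
\|v[u]\|_*\leq C\nu\|u\| .
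\end{equation}
Hence, on any fixed ball of $H^1$ and for small $\ve$, we can define
\[
I_\ve(u)=\frac12\|u\|^2+\frac{\sqrt2}{a^2\ve^2}(\tilde J-J_2)(v[u]).
\]
A critical point of $I_\ve$ has its spectrum in $\Omega_\ve$. On such functions $u\mapsto v[u]$ is a bijection onto the real $L^2$ functions with spectrum in $\Omega$, and $I_\ve(u)=\sqrt2(a\ve)^{-2}\tilde J(v[u])$. Therefore every nonzero critical point $u$ of $I_\ve$ gives a solitary wave
\begin{equation}\label{eta}
\eta=v[u]+\Theta(v[u]).
\end{equation}
The translation invariance of $J$ becomes
\begin{equation}\label{inv}
I_\ve\big(e^{-iy_1/(\sqrt2\ve)}u(\cdot-y)\big)=I_\ve(u),\qquad y\in\R^2 .
\end{equation}

We shall see that $I_\ve$ is close to $I_0(u)=\frac12\|u\|^2-\frac14\int|u|^4$. For $p=(q,\theta)\in(\R^2)^N\times(\R/2\pi\mathbb Z)^N$ put
\[
U_j=U(\cdot-q_j),\quad W_j=e^{i\theta_j}U_j,\quad W=\sum_jW_j,\quad Z_l=\frac{\partial W}{\partial p_l},\quad d=\min_{i\neq j}|q_i-q_j| .
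\]
We look for $u=W+\phi$. We first solve
\begin{equation}\label{aux}
\nabla I_\ve(W+\phi)=\sum_lc_lZ_l,\qquad(\phi,Z_l)=0,\quad l=1,\dots,3N,
\end{equation}
for all $p$ in $\Lambda_\ve=\{p:d>\frac9{10}|\log\ve|\}$. Then we choose $p$ so that all $c_l$ vanish. Gradients and Hessians of $I_\ve$ and $I_0$ are taken in $H^1$.

\section{The linear operator}
The following facts are classical; see \cite{gnn,kw,cgnt}.

\begin{proposition}\label{pr4.1}
The function $U$ and all its derivatives are $O(e^{-|y|})$. As $r\to\infty$, both $U(r)$ and $-U'(r)$ are asymptotic to $A_0r^{-1/2}e^{-r}$, with $A_0>0$. The kernel of $I_0''(U)$ in $H^1$ is spanned by $\partial_1U$, $\partial_2U$ and $iU$.
\end{proposition}

The three kernel elements are orthogonal, so the Gram matrix of the $Z_l$ is uniformly invertible for large $d$. By the equation for $U$,
\begin{equation}\label{I0'}
I_0'(W)\phi=-\re\int\Big(|W|^2W-\sum_j|W_j|^2W_j\Big)\bar\phi .
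\end{equation}
Every term in the bracket contains two different lumps. Hence, differentiating also in $p$,
\begin{equation}\label{err0}
\|\nabla I_0(W)\|+\|I_0''(W)Z_l\|\leq Ce^{-d}.
\end{equation}
Let $\Pi$ be the orthogonal projection onto $Y=\{Z_1,\dots,Z_{3N}\}^\perp$.

\begin{lemma}\label{le4.2}
For $d$ large, $\Pi I_0''(W):Y\to Y$ has a uniformly bounded inverse.
\end{lemma}

\begin{proof}
The operator is self-adjoint, so a uniform lower bound suffices. Suppose that along a sequence we have $d\to\infty$, $\phi\in Y$, $\|\phi\|=1$ and $I_0''(W)\phi=\sum c_lZ_l+o(1)$. Testing with the $Z_l$ and using \eqref{err0}, we get $c_l\to0$. Every weak limit of $e^{-i\theta_j}\phi(\cdot+q_j)$ then lies in the kernel of $I_0''(U)$ and is orthogonal to it, so it is zero. By Rellich's theorem and the decay of $U$, $|W|^2\phi\to0$ in $L^2$. Thus $\phi=I_0''(W)\phi+o(1)\to0$, a contradiction.
\end{proof}

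\section{The mean flow}
In this section we compute the first correction to $I_0$.

\begin{proposition}\label{pr5.1}
On every ball of $H^1$ we have $I_\ve=I_0+\ve I_1+O(\ve^{3/2})$ in $C^3$, where
\[
I_1(u)=\Gamma[\gamma](u)-\frac4{11}\int|u|^2f(TD)|u|^2 .
\]
Here $\gamma$ is smooth and independent of $\ve$ and $h$, and $\gamma$ and all its derivatives are $O(\langle\xi\rangle)$. In particular $I_1$ is a bounded quartic form on $H^1$.
\end{proposition}

\begin{proof}
By \eqref{six}, \eqref{vu} and Cauchy's estimate, replacing $\tilde J-J_2$ by $\tilde J_4$ changes $I_\ve$ by $O(\ve^{-2}\nu^4)=O(\ve^{3/2})$ in $C^3$. By Lemma \ref{le2.2},
\begin{gather*}
\tilde J_4(v)=-\frac18\int|\nabla v|^4-c^2\LL_4(v)-\frac{c^4}2\int B\,g(D)^{-1}B,\\
B=\LL_3'(v)=\tfrac12\big(v_{x_1}^2-|Vv|^2\big)-(vv_{x_1})_{x_1}-V\cdot(vVv).
\end{gather*}
Insert $v=\re(\zeta e^{ix_1})$, where $\zeta$ has its spectrum in $B_{1/10}(0)$. Only terms with two factors $\zeta$ and two factors $\bar\zeta$ survive. So $\tilde J_4(v)=\Gamma[S](\zeta)$ with a bounded symbol $S(\mu_1,\dots,\mu_4)$. By \eqref{depth}, setting $h=\infty$ and $c^2=2$ changes $S$ by $O(\ve^2)$, and we do so.

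Every multiplier in $\tilde J_4$ is evaluated near $\pm\be$, near $\pm2\be$, or near $0$. In the first two cases it is smooth. The last case arises from the low-frequency parts of $B$ and of $vVv$. We therefore split $S$ into three parts.

(i) \emph{The low-frequency part of $B$.} This is a bilinear expression in $\zeta,\bar\zeta$. Its symbol is Lipschitz, because $V$ is. For $v=\cos x_1$ we have
\[
Vv=\be\cos x_1,\qquad vVv=\tfrac12\be(1+\cos2x_1),\qquad B=-\tfrac12\cos2x_1 .
\]
This $B$ has mean zero, so the symbol vanishes at $\mu=0$. The contribution to $S$ is $O(|\mu|^2)$.

(ii) \emph{The low-frequency part of $vVv$ in the first term of $\LL_4$.} Its symbol is $\frac14(V(\be+\mu_1)+V(\be+\mu_2))=\frac12\be+O(|\mu|)$. Since $M_\infty(\mu_1-\mu_2)=O(|\mu|)$, the contribution to $S$ is $-\frac14f(\mu_1-\mu_2)+O(|\mu|^2)$.

(iii) \emph{The remaining terms.} Their symbol is smooth. Its value at $\mu=0$ is found by taking $v=\cos x_1$ and replacing integrals by mean values. As $f(2\be)=2$ and $g(2\be)=1$, this value is
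\[
-\frac3{64}-2\Big(\frac18-\frac3{16}\Big)-\frac14=-\frac{11}{64},
\]
in agreement with \cite{bgw2}.

Thus, for a fixed linear function $L$,
\[
S(\mu)=-\tfrac{11}{64}+L(\mu)-\tfrac14f(\mu_1-\mu_2)+O(|\mu|^2+\ve^2).
\]
After scaling, the quartic part of $I_\ve$ is $\Gamma[\gamma_\ve]$, where $\gamma_\ve=a^2S(\ve T\xi)\prod_ib_\ve(\xi_i)$ is uniformly bounded. Recall that $a^2=16/11$, and put
\[
\gamma(\xi)=a^2L(T\xi)+\frac18\sum_i\frac{P(\xi_i)}{1+|\xi_i|^2},\qquad r_\ve=\gamma_\ve+\frac14-\ve\gamma+\frac{4\ve}{11}f(T(\xi_1-\xi_2)).
\]
If $\ve\langle\xi\rangle<1/20$, then $|r_\ve|\leq C\ve^2\langle\xi\rangle^2$ by \eqref{b}. Otherwise $|r_\ve|\leq C\ve\langle\xi\rangle$. In both cases $|r_\ve|\leq C\ve^{3/2}\langle\xi\rangle^{3/2}$, and Lemma \ref{le2.3} completes the proof.
\end{proof}

\section{Interaction estimates}
The function $\Psi$ and the constant $\beta$ in \eqref{Xi} are
\[
\Psi(r)=\int U^3(y)U(y-r\be)\,dy,\qquad\beta=\frac{16}{11\pi}\Big(\int U^2\Big)^2 .
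\]
By Proposition \ref{pr4.1} and dominated convergence, there is $A_1>0$ such that
\begin{equation}\label{Psi}
\Psi(r)=(A_1+o(1))r^{-1/2}e^{-r},\qquad\Psi'(r)=-(1+o(1))\Psi(r)\quad\text{as }r\to\infty .
\end{equation}

\begin{lemma}\label{le6.1}
Uniformly for $p\in\Lambda_\ve$,
\begin{gather}
\|\nabla I_\ve(W)\|+\|I_\ve''(W)Z_l\|\leq C\ve^{9/10},\label{err}\\
\nabla_p\big[I_\ve(W)\big]=\nabla_p\Xi+O(\ve|\log\ve|^{-5}).\label{exp}
\end{gather}
\end{lemma}

\begin{proof}
Estimate \eqref{err} follows from \eqref{err0} and Proposition \ref{pr5.1}. For \eqref{exp} it is enough to treat $I_0$ and $I_1$.

Let $p_l$ be one of the parameters of $W_i$, and take $\phi=Z_l$ in \eqref{I0'}. The terms which are quadratic in $W_i$ and linear in $W_j$, $j\neq i$, add up to
\[
-\partial_{p_l}\re\int|W_i|^2W_i\overline{W_j}=-\partial_{p_l}\big[\cos(\theta_i-\theta_j)\Psi(|q_i-q_j|)\big].
\]
Each of the other terms is a product of four factors, counting $Z_l$, in which no lump occurs three times. The factors can then be grouped into two pairs of different lumps. Since
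\[
e^{-|y-q_j|}e^{-|y-q_m|}\leq e^{-5d/6}e^{-|y-q_j|/6}\quad\text{for }j\neq m,
\]
these terms are $O(e^{-5d/3})=O(\ve^{3/2})$.

Next expand $\Gamma[\gamma](W)$ into the terms $\Gamma[\gamma](W_{j_1},\dots,W_{j_4})$. Those with four equal indices do not depend on $p$. Any other term is the real part of a phase factor times the Fourier transform of a fixed Schwartz function on $\R^6$, evaluated at $(q_{j_1}-q_{j_4},\,q_{j_4}-q_{j_2},\,q_{j_3}-q_{j_4})$. Its gradient in $p$ is therefore $O(d^{-5})$.

It remains to consider the mean flow term. The function $|W|^2-\sum U_j^2$ and its derivatives in $p$ are $O(e^{-d/2})$ in $H^1$, so we may replace $|W|^2$ by $\sum U_j^2$. We have
\[
\int U_i^2f(TD)U_j^2=(\mathcal K*U^2*U^2)(q_i-q_j),
\]
where $\mathcal K$ is the convolution kernel of $f(TD)$. The kernel of $f(D)$ is $-\partial_1^2(2\pi|x|)^{-1}$, which equals $-(2x_1^2-x_2^2)/(2\pi|x|^5)$ for $x\neq0$. A change of variables gives $\mathcal K=-\frac2\pi K$ away from the origin. Cut off the Schwartz function $U^2*U^2$ smoothly at radius $|y|/2$ and apply the mean value theorem to $\nabla K$. This gives
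\[
\nabla(\mathcal K*U^2*U^2)(y)=-\frac2\pi\Big(\int U^2\Big)^2\nabla K(y)+O(|y|^{-5}).
\]
Each pair $i\neq j$ occurs twice, so $\nabla_p[I_1(W)]=\beta\nabla_p\sum_{i<j}K(q_i-q_j)+O(d^{-5})$. This proves \eqref{exp}.
\end{proof}

\section{The finite-dimensional reduction}

\begin{proposition}\label{pr7.1}
For small $\ve$ and $p\in\Lambda_\ve$, problem \eqref{aux} has a unique solution with $\|\phi\|\leq C\ve^{9/10}$. It depends smoothly on $p$, and $F(p)=I_\ve(W+\phi)$ satisfies
\begin{equation}\label{F}
\nabla F=\nabla\Xi+O(\ve|\log\ve|^{-5}).
\end{equation}
If $p$ is a critical point of the restriction of $F$ to $\{q_1=0\}$, then $W+\phi$ is a critical point of $I_\ve$.
\end{proposition}

\begin{proof}
By Lemma \ref{le4.2} and Proposition \ref{pr5.1}, $\Pi I_\ve''(W)$ is uniformly invertible on $Y$, and $I_\ve'''$ is bounded near $W$. In view of \eqref{err}, the contraction principle solves $\Pi\nabla I_\ve(W+\phi)=0$ in a ball of $Y$ of radius $C\ve^{9/10}$. It also gives $c_l=O(\ve^{9/10})$. Smoothness follows from the implicit function theorem.

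Differentiating $(\phi,Z_m)=0$, we find
\begin{equation}\label{dF}
\partial_{p_l}F=I_\ve'(W+\phi)Z_l-\sum_mc_m(\partial_{p_l}Z_m,\phi)=\sum_mc_m\big[(Z_m,Z_l)-(\partial_{p_l}Z_m,\phi)\big].
\end{equation}
By \eqref{err} and Taylor's formula, the middle expression is $I_\ve'(W)Z_l+O(\ve^{9/5})$. So \eqref{F} follows from \eqref{exp}. The matrix in the last expression of \eqref{dF} is invertible, so $\nabla F=0$ implies that all $c_m$ vanish.

Finally, by \eqref{inv} and uniqueness, $F$ is unchanged when $y$ is added to every $q_j$ and $y_1/(\sqrt2\ve)$ is subtracted from every $\theta_j$. Hence $\nabla_{q_1}F$ vanishes whenever all the other derivatives do.
\end{proof}

\section{Solving the reduced problem}
The function $\Xi$ does not depend on the common phase, while $F$ may. We deal with this by the following form of Wa\.zewski's retract principle.

\begin{lemma}\label{le8.1}
Let $F(\vartheta,w)$ be smooth near $\mathcal B=S^1\times\prod_i[-\rho_i,\rho_i]$. Assume that for each $i$ the function $w_i\partial_{w_i}F$ has a constant nonzero sign on $\mathcal B\cap\{|w_i|=\rho_i\}$. Then $F$ has a critical point in $\mathcal B$.
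\end{lemma}

\begin{proof}
Suppose not. Then every trajectory of $-\nabla F$ leaves $\mathcal B$. Let $\mathcal I$ be the set of indices for which the sign is negative, and let $\Sigma$ be the union of the closed faces $|w_i|=\rho_i$, $i\in\mathcal I$. A trajectory cannot leave $\mathcal B$ before it meets $\Sigma$, and it leaves transversally as soon as it does. Hence $\mathcal I$ is not empty, the first hitting time of $\Sigma$ is continuous, and the flow retracts $\mathcal B$ onto $\Sigma$. Restrict this retraction to a slice on which only the $w_i$, $i\in\mathcal I$, vary, and project onto these variables. We obtain a retraction of a cube onto its boundary, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Let $\ell$ be the large root of $\Psi(\ell)=\ve\beta\ell^{-4}$. By \eqref{Psi}, $\ell/|\log\ve|\to1$.

By (B1), the configurations near $z$ with first point $0$ have smooth coordinates $(r,\alpha)$, where $r=(r_{ij})_{ij\in E}$ are the distances and $z$ corresponds to $r=\mathbf 1$, $\alpha=0$. Denote these configurations by $z(r,\alpha)$, and regard $\E$ as a function of $(r,\alpha)$. At $(\mathbf 1,0)$ we have $\partial_{r_{ij}}\E=-\lambda_{ij}$ and $\nabla_\alpha\E=0$, and the matrix $\mathsf H=\nabla^2_\alpha\E$ is invertible. We introduce variables $(\vartheta,\psi,t,\alpha)$ on $\{q_1=0\}$ by
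\[
q=\ell\,z(r,\alpha),\qquad r_{ij}=1+\frac{t_{ij}-\log|\lambda_{ij}|}{\ell},\qquad e^{i\theta_j}=\sigma_je^{i(\vartheta+\psi_j)},\quad\psi_1=0 .
\]
Let $\vartheta\in S^1$, and let $(\psi,t,\alpha)$ range over a small fixed neighborhood of $0$. Then $p\in\Lambda_\ve$ for small $\ve$.

Put $\tilde F=F/\Psi(\ell)$. Since $K$ is homogeneous of degree $-3$, the second part of $\Xi/\Psi(\ell)$ equals $\ell\,\E(r,\alpha)$. Pairs outside $E$ are at distance at least $(1+\delta)\ell$ for a fixed $\delta>0$, so their terms $\Psi$ and $\Psi'$ are $o(\Psi(\ell))$. For $ij\in E$ the distance $|q_i-q_j|$ does not depend on $\alpha$, and by \eqref{Psi} and (B2),
\[
\sigma_i\sigma_j\Psi(|q_i-q_j|)/\Psi(\ell)\to\lambda_{ij}e^{-t_{ij}}\quad\text{in }C^1 .
\]
The error in \eqref{F} is $O(\Psi(\ell)/\ell)$, while $\partial_tq=O(1)$ and $\partial_\alpha q=O(\ell)$. Consequently, uniformly as $\ve\to0$,
\begin{align*}
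\partial_{t_{ij}}\tilde F&\to\lambda_{ij}e^{-t_{ij}}\cos(\psi_i-\psi_j)+\partial_{r_{ij}}\E(\mathbf 1,\alpha)=-\lambda_{ij}t_{ij}+O(|t|^2+|\psi|^2+|\alpha|),\\
\nabla_\psi\tilde F&\to-\nabla_\psi\sum_{ij\in E}\lambda_{ij}e^{-t_{ij}}\cos(\psi_i-\psi_j)=\mathsf L\psi+O(|t|^2+|\psi|^2),\\
\ell^{-1}\nabla_\alpha\tilde F&\to\nabla_\alpha\E(\mathbf 1,\alpha)=\mathsf H\alpha+O(|\alpha|^2).
\end{align*}
Here $\mathsf L$ is the invertible matrix of the form in (B3).

Diagonalize $\mathsf L$ and $\mathsf H$ by orthogonal changes of $\psi$ and $\alpha$. Take the box in which the components of $t$ and $\psi$ are bounded by $\rho$ and those of $\alpha$ by $\rho^2$. For every small $\rho$, the hypothesis of Lemma \ref{le8.1} holds once $\ve$ is small enough. We obtain a critical point of $F$ on $\{q_1=0\}$, and hence a solitary wave by Proposition \ref{pr7.1} and \eqref{eta}. Letting $\rho\to0$ slowly with $\ve$, we have $\psi\to0$ and $q_j/\ell\to z_j$.

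It remains to check \eqref{form}. We have $\eta=v[W]+v[\phi]+\Theta$. By \eqref{vu} and Lemma \ref{le3.1}, $\|v[\phi]+\Theta\|_*\leq C\nu\ve^{9/10}$. So this part is $o(1)$ in $L^2$ and $o(\ve)$ in $L^\infty$. By dominated convergence, $(b_\ve-1)\hat U\to0$ in $L^1\cap L^2$. Together with $\psi\to0$, this gives \eqref{form}.
\end{proof}

We identify $\R^2$ with $\mathbb C$. The next lemma is proved in the appendix.

\begin{lemma}\label{le8.2}
\emph{(a)} There are $\alpha,\tau\in(-0.03,0.03)$ such that
\[
z_1=0,\quad z_2=e^{i\alpha},\quad z_3=-e^{i\tau},\quad z_4=e^{i(2\pi/3+\tau)},\qquad\sigma=(1,1,1,-1),
\]
is a balanced cluster.

\emph{(b)} For every $N\geq4$, the points $0,1,\dots,N-3$ and $e^{\pm5\pi i/6}$, with all signs equal to $1$, form a balanced cluster.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th1}]
Apply Theorem \ref{th2} to these clusters, and let $X_j=T^{-1}z_j$. By \eqref{form}, the image of the measure $\eta^2dx$ under $x\mapsto\ve x/|\log\ve|$ converges weakly, without loss of mass, to a positive multiple of $\sum\delta_{X_j}$. Suppose that $\eta$ is invariant under an isometry, for each member of a sequence $\ve\to0$. The rescaled isometries have bounded translation parts. So a subsequence converges to an isometry which permutes the $X_j$.

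No nonzero translation preserves $\eta$. Any nontrivial rotation has a power with angle in $[2\pi/3,4\pi/3]$. Hence, if the symmetries are nontrivial, we may choose them so that their limit is not the identity. If they are rotations, the limit is then a nontrivial rotation.

In case (a) the points $X_1,\dots,X_4$ lie within $0.03$ of
\[
(0,0),\quad(1/\sqrt2,0),\quad(-1/\sqrt2,0),\quad(-1/\sqrt8,\sqrt3/2).
\]
The only pairs at distance less than $0.8$ are $X_1X_2$ and $X_1X_3$, so an isometry of this set fixes $X_1$ and $X_4$. Since $|X_4-X_3|<1<|X_4-X_2|$, it fixes all four points and is the identity. This proves (a).

In case (b) the convex hull of the $X_j$ is an isosceles triangle which is not equilateral, and its axis is the $x_1$-axis. Its only nontrivial symmetry is $x_2\mapsto-x_2$. This proves (b).
\end{proof}

\section{Appendix}
Here we prove Lemma \ref{le8.2}. We begin with some formulas for $K$. First,
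\begin{equation}\label{gradK}
\nabla K(y)=\frac{\big(3y_1(3y_2^2-y_1^2),\ 6y_2(y_2^2-2y_1^2)\big)}{(y_1^2+2y_2^2)^{7/2}}.
\end{equation}
Write $K(re^{it})=r^{-3}\kappa(t)$, so that $\nabla K(e^{it})=(-3\kappa+i\kappa')e^{it}$. The function $\kappa$ is even and $\pi$-periodic. With $s=\sin^2t$,
\begin{gather*}
\kappa=\frac{1-2s}{(1+s)^{5/2}},\qquad\kappa'=\frac{(6s-9)\sin2t}{2(1+s)^{7/2}},\qquad\kappa''=\frac{-9+90s-93s^2+18s^3}{(1+s)^{9/2}},\\
9\kappa^2+\kappa'^2=\frac{9(1+7s-24s^2+20s^3)}{(1+s)^7}\leq9 .
\end{gather*}
The numerator of $\kappa''$ lies between $-9$ and $-9+90s\leq9(1+s)^4$, so $|\kappa''|\leq9$. In the polar frame the entries of $r^5\nabla^2K$ are $12\kappa$, $-4\kappa'$ and $\kappa''-3\kappa$. Therefore
\begin{equation}\label{crude}
|\nabla K(y)|\leq3|y|^{-4},\qquad\|\nabla^2K(y)\|\leq24|y|^{-5}.
\end{equation}

In both clusters the graph $E$ is a triangle with a path attached at one vertex. The edge lengths, the direction of one side of the triangle and the directions of the edges of the path are local coordinates. So the constraints are independent. We shall also use the fact that a quadratic form is nondegenerate if it is positive definite on a subspace and negative definite on a complement.

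\begin{proof}[Proof of Lemma \ref{le8.2}(a)]
Here $E=\{12,13,14,34\}$. On the constraint manifold,
\begin{equation}\label{Ea}
\E=\kappa(\alpha)+\big[\kappa(\tau)+\kappa(\tfrac\pi3+\tau)+\kappa(\tfrac\pi3-\tau)\big]+K(z_2-z_3)+K(z_2-z_4).
\end{equation}
We work in the square $|\alpha|,|\tau|\leq0.03$.

\emph{Step 1: bounds on the individual terms.} For $|t|\leq0.03$ we have $s\leq0.0009$. Hence $\kappa''\leq-8.8$ and $3\kappa\geq2.98$.

For $|t-\frac\pi3|\leq0.03$ we have $0.723\leq s\leq0.776$. There the numerator of $\kappa''$ is decreasing and lies in $(13,14.3)$, and the denominator exceeds $11.5$. Since $\kappa(\frac\pi3)=-0.1234\ldots$ and $\kappa'(\frac\pi3)=-0.2748\ldots$, we get
\begin{equation}\label{k60}
0<\kappa''<1.25,\qquad0.23<-\kappa'<0.32,\qquad|\nabla K(e^{it})|<0.73 .
\end{equation}
So the bracket in \eqref{Ea} is an even function of $\tau$ with second derivative at most $-6.3$.

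Put $\omega_\pm=(\alpha\pm\tau)/2$, so that $|\omega_+|+|\omega_-|\leq0.03$. Then $z_2-z_3=2\cos\omega_-\,e^{i\omega_+}$ has length at least $1.99$, and $K(z_2-z_3)=\kappa(\omega_+)/(8\cos^3\omega_-)$. The derivatives of this term in $\alpha$ and $\tau$ are bounded by
\[
\frac{9|\omega_+|+3|\omega_-|}{16\cos^4\omega_-}<0.017 .
\]

The vector $y=z_2-z_4=2\cos(\frac\pi6+\omega_-)e^{i(\omega_+-\pi/6)}$ has $|y|\geq1.7$ and $0.224\leq s\leq0.277$. By \eqref{gradK},
\[
\mathbf g:=\nabla K(y)=\frac{\big(3\sqrt{1-s}\,(4s-1),\ 6\sqrt s\,(2-3s)\big)}{|y|^4(1+s)^{7/2}}.
\]
The denominator exceeds $16.9$. Also $\sqrt{1-s}\,|4s-1|<0.0952$ and $0<\sqrt s\,(2-3s)<0.629$. Hence $|\mathbf g_1|<0.017$ and $0<\mathbf g_2<0.224$. As $\sin(\frac\pi6+0.03)<0.526$, we conclude that
\begin{equation}\label{gb}
|\mathbf g|<0.225,\qquad|\mathbf g\cdot e^{i(\pi/6+\tau)}|<0.135,\qquad|\mathbf g\cdot e^{i(5\pi/6+\tau)}|<0.135 .
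\end{equation}

\emph{Step 2: condition (B1).} On the sides $|\alpha|=0.03$ the outward derivative of $\E$ is at most $-0.264+0.017+0.225<0$. Since $\partial_\tau y=e^{i(\pi/6+\tau)}$, on the sides $|\tau|=0.03$ it is at most $-0.189+0.017+0.135<0$. So $\E$ attains its maximum over the square at an interior point, which we now fix. By \eqref{crude}, the Hessian in $(\alpha,\tau)$ of the last two terms of \eqref{Ea} has norm at most
\[
\sum_{r\in\{1.7,\,1.99\}}(48r^{-5}+3r^{-4})<5.5<6.3 .
\]
Hence the maximum is nondegenerate.

\emph{Step 3: conditions (B2) and (B3).} Note that $z_4-z_3=e^{i(\pi/3+\tau)}$. Take the scalar product of \eqref{lag} at $z_4$ with $e^{i(\pi/6+\tau)}$ and with $e^{i(5\pi/6+\tau)}$. This gives
\[
-\tfrac{\sqrt3}2\lambda_{34}=H(\tau)-\mathbf g\cdot e^{i(\pi/6+\tau)},\qquad-\tfrac{\sqrt3}2\lambda_{14}=H(-\tau)-\mathbf g\cdot e^{i(5\pi/6+\tau)},
\]
where
\[
H(\tau)=-\tfrac{3\sqrt3}2\kappa(\tfrac\pi3+\tau)-\tfrac12\kappa'(\tfrac\pi3+\tau)+\kappa'(\tfrac\pi3-\tau).
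\]
We have $H(0)=\frac{3\sqrt3}4(\frac47)^{7/2}=0.1832\ldots$, and $|H'|<1.3$ by \eqref{k60}. So $0.144<H(\pm\tau)<0.223$. By \eqref{gb}, both $\lambda_{14}$ and $\lambda_{34}$ lie in $(-\frac12,0)$.

Next take the scalar product of \eqref{lag} at $z_2$ with $z_2$, and of \eqref{lag} at $z_3$ with $z_3$. Since $|\nabla K(z_2-z_3)|<0.2$, we obtain
\[
\lambda_{12}\geq2.98-0.2-0.225>2,\qquad\lambda_{13}\geq2.98-0.2-0.73-\tfrac12\lambda_{34}>2 .
\]
This proves (B2). The form in (B3) is
\[
\lambda_{12}\psi_2^2+\lambda_{13}\psi_3^2+\lambda_{14}\psi_4^2+\lambda_{34}(\psi_3-\psi_4)^2 .
\]
It is positive definite on $\{\psi_4=0\}$ and negative definite on the $\psi_4$-axis, so it is nondegenerate.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le8.2}(b)]
Let $n=N-3$. Parametrize the constraint manifold by $z_\pm=e^{i(\tau\pm5\pi/6)}$ and $z_{l+1}=e^{i\alpha_1}+\dots+e^{i\alpha_l}$, $1\leq l\leq n$. By reflection in the real axis, $\E$ is even in $(\tau,\alpha)$. So $(0,0)$ is a critical point, and all quantities below are evaluated there. The distances $d_l=|l-z_\pm|$ exceed $l+0.86$. Hence $\sum d_l^{-4}<0.11$ and $\sum d_l^{-5}<0.06$.

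\emph{Step 1: condition (B1).} By \eqref{crude},
\[
\partial_\tau^2\E\geq2\kappa''(\tfrac\pi6)+\kappa''(\tfrac\pi2)-2\sum_l(24d_l^{-5}+3d_l^{-4})>6-3.6>0 .
\]
Now consider the second variation in $\alpha$. A pair of points of the row at distance $m$ contributes $3m^{-4}\sum\alpha_j^2-12m^{-5}(\sum\alpha_j)^2$, where the sums run over the $m$ edges between them. The pairs with $m=1$ give $-9|\alpha|^2$. Each edge lies between at most $m$ pairs at distance $m$, so the pairs with $m\geq2$ give at most $3\sum_{m\geq2}m^{-3}|\alpha|^2\leq0.61|\alpha|^2$. By \eqref{crude}, the pairs containing $z_+$ or $z_-$ give at most
\[
2\sum_l(24\,l\,d_l^{-5}+3d_l^{-4})|\alpha|^2\leq54\sum_ld_l^{-4}|\alpha|^2\leq6|\alpha|^2 .
\]
So the Hessian is negative definite in $\alpha$ and positive in $\tau$. It is therefore nondegenerate.

\emph{Step 2: conditions (B2) and (B3).} By \eqref{gradK}, $\partial_1K<0$ in the cone $y_1>\sqrt3|y_2|$. Sum \eqref{lag} over the points to the right of an edge of the row. All the differences which remain lie in this cone, so the multiplier of that edge is positive.

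Let $\lambda$ be the common multiplier of the edges from $0$ to $z_\pm$, and let $\lambda'$ be that of the edge from $z_-$ to $z_+$. By \eqref{gradK}, $\nabla K(z_+)=(0,-1.717\ldots)$ and $\nabla K(z_+-z_-)=(0,0.530\ldots)$. Moreover $\partial_1K(z_+-l)>0$ and $\partial_2K(z_+-l)<0$ for $l\geq1$. The two components of \eqref{lag} at $z_+$ therefore give
\[
0<\lambda=\frac2{\sqrt3}\sum_{l=1}^n\partial_1K(z_+-l)<0.4,\qquad\lambda'>1.71-0.54-\frac\lambda2>0 .
\]
All the multipliers are positive, which is (B2). Since the graph $E$ is connected, the form in (B3) is positive definite.
\end{proof}

\end{document}
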